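# Hodge–de Rham theory with large coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal L$ be a polarised integral variation of Hodge structure on the complement $X^*$ of a normal crossing divisor in a smooth projective variety, and let $G$ be its algebraic monodromy group. We bound the degrees in which the local system attached to an irreducible representation of $G$ can have cohomology, when the highest weight tends to infinity in any direction of the closed Weyl chamber. If $X^*$ is compact and $G$ is simple, all but finitely many of these local systems have no cohomology in degrees below both the real rank of $G$ and the codimension of the weakly special subvarieties. The same finite exceptional set serves for all finite étale covers. This is an analogue, for arbitrary period maps and possibly thin monodromy, of the vanishing theorems of Raghunathan, Borel–Wallach and Zuckerman for lattices.

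**Mathematics Subject Classification (2020):** 14D07 (primary), 14F17, 32G20, 32S35 (secondary).

## 1. Introduction

The cohomology of a polarised variation of Hodge structure (VHS) on the complement of a normal crossing divisor carries a mixed Hodge structure [Sa]. Its weight filtration, the subject of El Zein's article [EZ], expresses this cohomology through the intersection cohomology of the strata. The theory does not say which of these groups vanish. We study that question for all tensor constructions of a given variation together.

**Hypothesis.** *$X$ is a connected smooth projective variety of dimension $n$, $Y=\bigcup Y_j$ is a simple normal crossing divisor, possibly empty, and $X^*=X-Y$. The local system $\mathcal L$ is a polarised integral VHS on $X^*$ with unipotent local monodromy. The Zariski closure $G$ of its monodromy is connected.*

The complex Lie algebra $\mathfrak g$ of $G$ is semisimple. Let $V_\lambda$ be the local system defined by the irreducible representation of $G$ of highest weight $\lambda$.

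**Notation.** Put $Y_K=\bigcap_{j\in K}Y_j$ and $Y_K^*=Y_K-\bigcup_{j\notin K}Y_j$, taken one component at a time, with $Y_\emptyset=X$. Let $N_j$ be the logarithms of the local monodromies and $W^K=W(\sum_{j\in K}N_j)$. The $W^K$-graded limit of $\mathcal L$ is a direct sum $\mathcal L^K$ of polarisable integral VHS on $Y_K^*$ [CK, Sc].

Let $Z\subset X$ be an irreducible subvariety with generic point in $Y_K^*$. We attach three objects to it.

- $\mathfrak h_Z$ is the Lie algebra of the algebraic monodromy group of $\mathcal L^K$ on the smooth part of $Z\cap Y_K^*$. It is semisimple. It embeds in $\mathfrak g$, up to conjugation, as a Levi factor of the monodromy algebra of the punctured normal bundle of $Y_K$ over that part of $Z$.
- For a real weight $m$ of $\mathfrak h_Z$, viewed as a semisimple element, $\delta_Z(m)$ is the codimension of the zero set of the vector field $m$ on the flag variety $\check D_Z$ of the Hodge filtration of $\mathfrak h_Z$. Thus $\delta_Z(0)=0$, and $\delta_Z(m)=\dim\check D_Z$ for regular $m$.
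- For a dominant real weight $\mu$ of $\mathfrak g$, $\Delta_Z(\mu)$ is the moment polytope obtained by restricting the compact coadjoint orbit of $\mu$ to $\mathfrak h_Z$; see (2.3).

The *defect* in the direction $\mu$ is
$$s(\mu)=\max\{\dim Z-\delta_Z(m)\ :\ Z\subset X,\ m\in\Delta_Z(\mu)\}\ \ge 0. \tag{1}$$

**Theorem 1.** *Let $\lambda_\nu$ be dominant weights with $|\lambda_\nu|\to\infty$ and $\lambda_\nu/|\lambda_\nu|\to\mu$. Let $U_\nu$ be arbitrary unitary local systems on $X$, and put $E_\nu=V_{\lambda_\nu}\otimes U_\nu$. Suppose $|i-n|>s(\mu)$.*

*i) For $\nu$ large,*
$$IH^i(X,E_\nu)=H^i(X^*,E_\nu)=H^i_c(X^*,E_\nu)=0 .$$

*ii) If $Y$ is empty, then for any fixed Kähler metric the least eigenvalue of the Laplacian on $E_\nu$-valued $i$-forms tends to infinity.*

The direction $\mu$ may lie on a wall of the chamber. This is what allows a statement about all representations. Let $c\le n$ be the least codimension of a subvariety $Z$ with $\mathfrak h_Z\ne\mathfrak g$, points included. For compact $X^*$ this is the least codimension of a proper weakly special subvariety.

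**Theorem 2.** *Suppose that $Y$ is empty and $\mathfrak g$ is simple.*

*i) There is a finite set of weights outside which*
$$H^i(X',V_\lambda)=0\qquad\text{for } i<\min(c,\operatorname{rank}_{\mathbb R}G)$$
*on every finite étale cover $X'$ of $X$.*

*ii) For all but finitely many $\lambda$ in any closed cone whose nonzero elements are regular, the same holds for all $i<c$.*

So if infinitely many $V_\lambda$ have cohomology in a degree $i$ below the real rank, then $X$ contains a weakly special subvariety of codimension between $1$ and $i$.

**Theorem 3.** *In Theorem 1, suppose $s(\mu)=0$. For $\lambda=\lambda_\nu$ and $\nu$ large, the weight spectral sequence of $H^*(X^*,V_\lambda)$ degenerates at $E_1$, and*
$$\dim H^n(X^*,V_\lambda)=(-1)^n\chi(X^*)\dim V_\lambda .$$

In the following two cases no assumption on subvarieties is needed.

**Theorem 4.** *i) Take a central division algebra of odd prime degree over an imaginary quadratic field, with an involution of the second kind of signature $(p,q)$, $pq\neq0$. Let $X$ be any smooth variety of dimension $n>0$ with a finite map to the associated connected Shimura variety of neat level. Then $H^i(X,V_\lambda)=0$ for $i<\min(n,p,q)$, for all but finitely many $\lambda$. For large $\lambda$ in a closed regular cone, only $H^n$ can be nonzero.*

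*ii) Let $\mathcal L_1,\dots,\mathcal L_g$ come from non-isotrivial, pairwise geometrically non-isogenous families of elliptic curves over $X^*$, with unipotent local monodromy. Suppose that their $j$-invariants define a finite map $X\to(\mathbb P^1)^g$. Fix $\varepsilon>0$. If $k_a\ge\varepsilon k_1+\sum_{b>a}k_b$ for all $a$, and $k_1$ is large, then*
$$H^i\Big(X^*,\bigotimes_a\operatorname{Sym}^{k_a}\mathcal L_a\Big)=0\qquad\text{for } i\ne n .$$

*Earlier work.* For cocompact lattices, vanishing in low degrees is due to Raghunathan [Ra] in degree one, and to Borel–Wallach and Zuckerman below the real rank [BW]. The sharp form is in [VZ], and regular weights on noncompact arithmetic quotients are treated in [LS]. These results rest on harmonic analysis on $\Gamma\backslash G$, which is not available for a general period map. Ranges uniform in $\lambda$ are also known for mapping class groups and some related groups, by homological stability [MPPR].

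For general varieties there are $L^2$-vanishing theorems [Gr, DW]. Approximation results of the kind studied in [GSS] can turn these into bounds $o(\dim V_\lambda)$, but not into vanishing. Theorem 1 may also be compared with generic vanishing for characters [GL].

The closest analytic result is that of Bismut, Ma and Zhang [BMZ]; see also [CL]. They obtain a spectral gap in all degrees when the symbol of the Higgs field has no zeros on the bundle of coadjoint orbits. For a VHS this symbol always has zeros, and our work concerns what happens there.

*The local results.* Harmonic forms $\varphi_\nu$ of degree $n-d$ concentrate on the zero set of the symbol. The products $\varphi_\nu\wedge\bar\varphi_\nu$ converge to a current which is closed for two differentials. The Hodge–Riemann relations show that it is nonzero. It is therefore carried in part by an analytic manifold with $d$ directions of excess tangency (3.1). This step was suggested by Kohn's multipliers and the work of Diederich and Fornaess [Ko, DF].

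Such a manifold yields non-isolated critical points of a rational function of the periods on $X\times\bar X$. The Ax–Schanuel theorem [BCFN] then produces an algebraic subvariety as in (1). This is the Key lemma (2.5).

*The boundary.* Mass escaping to infinity is transferred to a stratum in (4.2), using the norm estimates for degenerating Hodge structures. The passage from intersection cohomology to $H^*(X^*)$ in (5.1) follows the point of view of [EZ].

*Limits of the results.* The thresholds are not effective, and we prove no converse to Theorem 1. The number $s(\mu)$ depends on the compactification: it is at least $n-1$ as soon as $\mathfrak h_{Y_j}=0$ for one boundary divisor. Examples in (5.4) show that the term $c$ in Theorem 2 cannot be omitted.

## 2. Local invariants of a variation

In this section $M$ is a smooth quasi-projective variety carrying a direct sum of polarised integral VHS, and $\mathfrak g$ is the Lie algebra of its algebraic monodromy group. This group need not be connected.

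### Preliminaries

**(2.1) The grading.** The algebra $\mathfrak g$ is semisimple and defined over $\mathbb Q$. It forms a sub-VHS of the endomorphisms, and locally the period map $\Phi$ takes values in one orbit of the connected real monodromy group [De1, An].

Trivialise the local system over a simply connected open set $B$. At $x\in B$, the Hodge decomposition $\mathfrak g=\bigoplus\mathfrak g^p$ is the eigenspace decomposition of an element $H(x)\in\mathfrak g$. The adjoint of $\xi\in\mathfrak g^p$ for the Hodge metric is $\xi^*=-(-1)^p\bar\xi$. The flat connection is
$$d=\nabla+\theta+\theta^*,$$
where $\nabla$ is unitary and preserves the grading, $\theta$ is a $(1,0)$-form with values in $\mathfrak g^{-1}$, and $\theta^*(\bar v)=\theta(v)^*$.

The element $H$ is a rational function of the pair of opposite flags $(F,\bar F)$. Hence $H$, $\theta$ and $\theta^*$ extend holomorphically near the diagonal of $B\times\bar B$. For a tangent vector $(v,\bar w)$ we always write $e=\theta(v)$ and $f=\theta^*(\bar w)$. In that direction, for a constant $\xi\in\mathfrak g$ with homogeneous components $\xi_p$,
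$$dH=e-f,\qquad d(\xi_p)=[e+f,\xi_p]-[e+f,\xi]_p. \tag{2}$$

**(2.2) Coefficients.** A *$\mathfrak g$-variation* is a polarised complex VHS $E=\bigoplus E^p$ with an action of the local system $\mathfrak g$, compatible with gradings and adjoints, whose Higgs field is the action of $\theta$. We write $h$ for its Hodge metric and $Q=\bigoplus(-1)^ph|_{E^p}$ for its flat Hermitian form.

The eigenspaces of $H$, renumbered by integers, make $V_\lambda$ a $\mathfrak g$-variation. The same holds for $V_\lambda\otimes U$ when $U$ is unitary.

On forms with values in $E$ put
$$D'=\nabla^{1,0}+\theta^*,\quad D''=\nabla^{0,1}+\theta,\quad D=D'+D'',\quad D^c=i(D''-D').$$
The form $Q$ satisfies the Leibniz rule for $(d,D)$ and for $(d^c,D^c)$. A form has *pure type* if, for some $P$, its component of bidegree $(a,b)$ has values in $E^{P-a}$ for every $a$.

**(2.3) Moment polytopes.** Call $\mu\in\mathfrak g^\vee$ *Hermitian* if $\mu(\xi^*)=\overline{\mu(\xi)}$. Such a form is conjugate to a unique dominant real weight, which is determined by the values at $\mu$ of the invariant polynomials.

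Let $\Lambda$ be a compact set of dominant real weights and $\mathfrak h\subset\mathfrak g$ a semisimple subalgebra. Choose a compact real form whose involution preserves $\mathfrak h$. Restrict to $\mathfrak h$ all Hermitian conjugates of elements of $\Lambda$. The resulting dominant weights of $\mathfrak h$ form a compact set $\Delta_{\mathfrak h}(\Lambda)$, which depends only on the conjugacy class of the embedding. We write $\Delta_Z$ for $\Delta_{\mathfrak h_Z}$.

The set $\Delta_{\mathfrak h}(\mu)$ is homogeneous and continuous in $\mu$. For $\mathfrak h'\subset\mathfrak h$ we have $\Delta_{\mathfrak h'}(\Delta_{\mathfrak h}(\Lambda))\subset\Delta_{\mathfrak h'}(\Lambda)$. By Guillemin and Sternberg [GS], the highest weights of the restriction of $V_\lambda$ to $\mathfrak h$ lie in $\Delta_{\mathfrak h}(\lambda)$.

**(2.4) Characteristic manifolds.** Let
$$\mathcal M=\{(x,\mu)\in B\times\mathfrak g^\vee:\ \mu\text{ is Hermitian at }x\},$$
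and let $\mathcal M_\Lambda$ be the part where $\mu$ is conjugate to an element of $\Lambda$. The real analytic manifold $\mathcal M$ has complexification $B\times\bar B\times\mathfrak g^\vee$. Sections of $\operatorname{Sym}\mathfrak g$ are functions on $\mathcal M$.

For $u=(v,\bar w)\in T_xB\oplus\overline{T_xB}$, the derivations
$$D'_u=\nabla_v+\operatorname{ad}\theta^*(\bar w),\qquad D''_u=\nabla_{\bar w}+\operatorname{ad}\theta(v)$$
define complex tangent vectors to $\mathcal M$. They have the following properties.

a) $D'_u+D''_u$ is the derivative in the direction $u$ at constant $\mu$.

b) Both annihilate the invariant polynomials.

c) The conjugate of the vector field $\operatorname{ad}\xi$ is $-\operatorname{ad}\xi^*$. So for $u'=(-w,\bar v)$ we have $\overline{D'_u}=D''_{u'}$ and $\overline{D''_u}=-D'_{u'}$.

d) For $|\tau|=1$, the rotation $r_\tau(x,\mu)=(x,\mu\circ\tau^{\operatorname{ad}H(x)})$ preserves $\mathcal M_\Lambda$ and $\nabla$. It multiplies $\operatorname{ad}\theta$ by $\tau$ and $\operatorname{ad}\theta^*$ by $\tau^{-1}$. So it sends $D'_u$ and $D''_u$ to nonzero multiples of $D'_{u_\tau}$ and $D''_{u_\tau}$, where $u_\tau=(v,\tau^{-1}\bar w)$.

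At a point of a real analytic submanifold $S\subset\mathcal M$, let $\mathcal W$ be the space of those $u$ for which both $D'_u$ and $D''_u$ lie in $TS\otimes\mathbb C$. Let $\mathcal W_0$ be its projection to $T_xB$. By c), its projection to $\overline{T_xB}$ is $\overline{\mathcal W_0}$.

**Definition.** *A nonempty real analytic submanifold $S\subset\mathcal M$ is characteristic of rank $\ge d$ if, at each of its points, $\mu\circ\theta=0$ and $\dim\mathcal W_0\ge d$.*

### From characteristic manifolds to subvarieties

**(2.5) Key lemma.** *If $\mathcal M_\Lambda$ contains a characteristic manifold of rank $\ge d$, then there are an irreducible subvariety $Z\subset M$ and an $m\in\Delta_Z(\Lambda)$ with $\dim Z-\delta_Z(m)\ge d$.*

We use the Ax–Schanuel theorem in the following form [BCFN, Theorem A].

*Let $P\to Z$ be an algebraic principal bundle under a connected semisimple group $G_Z$, with a flat connection whose Galois group is $G_Z$. Let $A\subset P$ be an irreducible subvariety, and let $\mathcal V$ be an irreducible analytic subvariety of the intersection of $A$ with a leaf. If the projection of $\mathcal V$ is Zariski dense in $Z$, then $\dim A\ge\dim\mathcal V+\dim G_Z$.*

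**Sublemma.** *Let $\mathcal Z\subset B$ be a connected complex submanifold and $Z$ its Zariski closure in $M$. Regard $\mathfrak h_Z$ as a subalgebra of $\mathfrak g$ by taking a base point on $\mathcal Z$, so that $\Phi(\mathcal Z)\subset\check D_Z$.*

*i) If $\Phi(\mathcal Z)$ lies in a closed subvariety $O\subset\check D_Z$, then $\dim\mathcal Z\le\dim Z-\operatorname{codim}O$.*

*ii) Let $R$ be a rational function on the flag variety of $\mathfrak g$, regular along $\Phi(\mathcal Z)$. Suppose that every point of $\mathcal Z$ is a critical point of $R\circ\Phi$ on $B$. Then $(\xi R)\circ\Phi$ is constant on $\mathcal Z$ for every $\xi\in\mathfrak h_Z$.*

*Proof.* Replace $Z$ by a finite étale cover of its smooth locus, so that its algebraic monodromy group $G_Z$ is connected. By analytic continuation we may replace $\mathcal Z$ by a small open part lifted to this cover.

The flat $G_Z$-bundle $P\to Z$ is algebraic with regular singularities, so its Galois group is $G_Z$ [De2]. The Hodge filtration is algebraic [Sc] and gives an equivariant morphism $P\to\check D_Z$. In local flat coordinates this morphism is $(z,g)\mapsto g\Phi(z)$, and the leaves are given by $g=\text{const}$.

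Let $A$ be the Zariski closure of $\mathcal Z\times\{1\}$. On a smooth dense open subset $A^\circ$, the intersections with the leaves are manifolds of one dimension $a$. One of them contains an open part of $\mathcal Z\times\{1\}$, so its projection is Zariski dense. Therefore
$$\dim\mathcal Z\le a\le\dim A-\dim G_Z .$$
In case i), $A$ lies in the inverse image of $O$, which has dimension $\dim Z+\dim G_Z-\operatorname{codim}O$. This proves i).

The inequality also shows that $g:A^\circ\to G_Z$ is locally a submersion. Put $\tilde R(z,g)=R(g\Phi(z))$. The condition $\partial_z\tilde R=0$ is algebraic on $P$, so it holds on $A$ wherever $\tilde R$ is regular. Thus locally on $A^\circ$ we have $\tilde R=\kappa(g)$ for a holomorphic function $\kappa$.

Differentiate this identity along $A^\circ$. Since $\partial_z\tilde R=0$ and $g$ is a submersion, we get $\partial_g\tilde R=d\kappa(g)$ on $A^\circ$. Setting $g=1$ gives ii). $\square$

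*Proof of the Key lemma.* Let $S$ be the characteristic manifold.

1) *A foliation by critical loci.* Consider the map $(\sigma,\tau)\mapsto r_\tau\sigma$ on $S\times S^1$, and replace $S$ by the image of a small open set where it has constant rank. By d), the new $S$ is still characteristic of rank $\ge d$ and contained in $\mathcal M_\Lambda$. It is now locally invariant under rotations. Shrink it so that it is connected and $\mathcal W$, $\mathcal W_0$ have constant rank.

By a), $\mathcal W$ extends to a holomorphic distribution on the complexification $S_{\mathbb C}$, tangent to the sets $\mu=\text{const}$. Shrinking again, we may assume that the involutive distribution it generates has constant rank, and that its projection to the first factor $B$ has constant rank.

The leaf through $\sigma=(x,\mu)\in S$ is $\mathcal Z_\sigma\times\{\mu\}$, where $\mathcal Z_\sigma\subset B\times\bar B$. Put $R_\mu=\mu(H)$. Both $\mu\circ\theta$ and $\mu\circ\theta^*$ vanish on $S$, hence on $S_{\mathbb C}$. By (2), $\mathcal Z_\sigma$ consists of critical points of $R_\mu$.

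2) *The monodromy of the leaves.* The variety $M\times\bar M$ carries the direct sum of the given variation and its conjugate, with period map $(F(z),\bar F(z'))$. The function $R_\mu$ is a rational function of this period map. Let $\mathfrak l_\sigma\subset\mathfrak g\oplus\mathfrak g$ be the monodromy algebra of the Zariski closure of $\mathcal Z_\sigma$.

The following hold at $\sigma$, for $\mathfrak l=\mathfrak l_\sigma$ and all $u=(v,\bar w)\in\mathcal W$:
$$(H,-H)\text{ normalises }\mathfrak l,\qquad (e,f)\in\mathfrak l,\qquad d(\xi R_\mu)(u)=0\ \text{ for all }\xi\in\mathfrak l. \tag{3}$$
The first two follow from (2.1), applied to the smooth locus of the Zariski closure, and from continuity. The third is part ii) of the Sublemma.

The algebras $\mathfrak l_\sigma$ are defined over $\mathbb Q$, so there are only countably many. By Baire's theorem there is an $\mathfrak l$ such that $\{\sigma:\mathfrak l_\sigma=\mathfrak l\}$ lies in no proper analytic subset of $S$. Fix this $\mathfrak l$. The conditions (3) are analytic in $\sigma$, so they hold on all of $S$.

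Let $\mathfrak h$ be the first projection of $\mathfrak l$, and let $\mathfrak l_1=\{\xi:(\xi,0)\in\mathfrak l\}$, an ideal of $\mathfrak h$. Both are real and graded at each point of $S$, hence stable under $*$. Apply (3) at $r_\tau\sigma$. By d) we get $(e,\tau^{-1}f)\in\mathfrak l$ for $\tau$ near $1$. Therefore $\theta(\mathcal W_0)\subset\mathfrak l_1$.

3) *The form $\mu|_{\mathfrak h}$ is fixed by $\theta(\mathcal W_0)$.* If $F$ is moved by $\xi\in\mathfrak g$ while $\bar F$ stays fixed, then to first order $H$ changes by $\sum_{p>0}[\xi_{-p},H]$. Hence
$$(\xi,0)R_\mu=\sum_{p>0}p\,\mu(\xi_{-p}).$$
Let $\xi\in\mathfrak l_1$ be homogeneous of degree $-q$ at $x$. By (2), the last condition in (3) becomes
$$\mu([e,\xi])=0\quad(q=0),\qquad \mu([e,\xi])=\mu([f,\xi])\quad(q\ge1).$$
At $r_\tau\sigma$, with the vector $u_\tau$, the two sides of the second equation are multiplied by $\tau^{-q-1}$ and $\tau^{-q}$ respectively. So both sides vanish.

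Now $f$ runs through $\theta(\mathcal W_0)^*$ and $\mu$ is Hermitian. Taking adjoints in $\mu([f,\xi])=0$ gives $\mu([e,\xi])=0$ also for $\xi\in\mathfrak l_1$ of positive degree. Since $\mathfrak l_1$ is a direct factor of $\mathfrak h$, we conclude that
$$\mu([\theta(\mathcal W_0),\mathfrak h])=0 .$$
Put $m=\mu|_{\mathfrak h}$. For $u\in\mathcal W$, the coadjoint actions of $e$ and $f$ annihilate $m$. As $e$ and $f$ are homogeneous, they annihilate each homogeneous component $m_p$.

4) *The subvariety.* The element $H$ normalises $\mathfrak h$ on all of $S_{\mathbb C}$. So the $m_p$ are holomorphic functions $S_{\mathbb C}\to\mathfrak h^\vee$, and by (2) the elements $e$ and $f$ normalise $\mathfrak h$ for every vector tangent to a leaf. The derivative of $m_p$ along such a vector is
$$(e+f)m_p-((e+f)m)_p .$$
By 3) it vanishes along $\mathcal W$. Hence the $m_p$ are constant on the leaves. The component of degree $p-1$ of the derivative now shows that $e\,m_p=0$ for every vector tangent to a leaf.

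Choose $\sigma=(x,\mu)$ with $\mathfrak l_\sigma=\mathfrak l$. The first projection $\mathcal Z$ of $\mathcal Z_\sigma$ is a germ of submanifold at $x$, of dimension at least $d$. Its Zariski closure $Z$ is dominated by that of $\mathcal Z_\sigma$, so $\mathfrak h_Z=\mathfrak h$.

Let $\mathfrak c\subset\mathfrak h$ be the common stabiliser of the $m_p$. At $x$ it is graded and $*$-stable. Hence it is reductive, and the orbit $O$ of $\Phi(x)$ under the corresponding connected group is closed in $\check D_Z$.

Along $\mathcal Z_\sigma$ the derivative of $\Phi$ is given by $e$. This element lies in $\mathfrak h$, because $\Phi(\mathcal Z)\subset\check D_Z$ and $\mathfrak h$ is graded. Therefore it lies in $\mathfrak c$, and $\Phi(\mathcal Z)\subset O$. Part i) of the Sublemma gives
$$d\le\dim Z-\operatorname{codim}O .$$

It remains to show that $\delta_Z(m)\le\operatorname{codim}O$. View $m$ as an element of $\mathfrak h$. It is Hermitian, hence semisimple, and it lies in the centraliser $\mathfrak c'$ of $\mathfrak c$ in $\mathfrak h$. This centraliser is reductive.

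Write the grading element of $\mathfrak h$ at $x$ as $H_1+H_2$, where $H_1$ is the grading element of $[\mathfrak c,\mathfrak c]$. The centre of $\mathfrak c$ has degree zero, so $H_2$ is a semisimple element of $\mathfrak c'$. Conjugate $m$ inside $\mathfrak c'$ so that it commutes with $H_2$. It then has degree zero and commutes with $\mathfrak c$, so its vector field vanishes along $O$.

Finally, $m$ is conjugate to an element of $\Delta_Z(\Lambda)$, because $\mathfrak h$ is $*$-stable and $\sigma\in\mathcal M_\Lambda$. $\square$

## 3. Limits of harmonic forms in the local case

The constructions of (2.1), (2.2) and (2.4) make sense for any horizontal holomorphic map from $B$ to the period domain of $\mathfrak g$.

**Local hypothesis.** *$B\subset\mathbb C^n$ is a simply connected domain. On $B$ we are given horizontal holomorphic maps $\Phi_\nu$ and Kähler metrics $\omega_\nu$, converging in $C^\infty_{\rm loc}$ to such a map $\Phi$ and to a Kähler metric. Each $E_\nu$ is a $\mathfrak g$-variation for $\Phi_\nu$. There are numbers $t_\nu\to\infty$ and a compact set $\Lambda$ such that the highest weights of $E_\nu$ are at distance $o(t_\nu)$ from $t_\nu\Lambda$.*

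**(3.1) Proposition.** *Let $d\ge1$, and let $\varphi_\nu$ be $E_\nu$-valued forms of degree $n-d$ and of pure type. Suppose that $\varphi_\nu$, $D\varphi_\nu$, $D^c\varphi_\nu$ and $D^*\varphi_\nu$ are bounded in $L^2(B)$. Suppose also that, for a smooth semipositive $(1,1)$-form $\eta$ and some $\chi\in C_c(B)$,*
$$\liminf_\nu\Big|\int_B\chi\,Q(\varphi_\nu,\varphi_\nu)\wedge\eta^d\Big|>0. \tag{4}$$
*Then the space $\mathcal M_\Lambda$ of $\Phi$ contains a characteristic manifold at each point of which $\eta$ has rank at least $d$ on $\mathcal W_0$.*

The proof uses three lemmas. We pass to subsequences freely.

### The limit current

Let $\operatorname{Op}_\nu:\operatorname{Sym}\mathfrak g\to\operatorname{End}E_\nu$ be symmetrisation, with $\xi\in\mathfrak g$ acting as $\xi/t_\nu$. This map is flat and $\mathfrak g$-equivariant, so it commutes with $D$ and $D^c$.

Let $\gamma$ be a compactly supported continuous $2d$-form on $B$ with coefficients in $\operatorname{Sym}\mathfrak g$. Put
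$$T_\nu(\gamma)=\int_BQ(\operatorname{Op}_\nu(\gamma)\wedge\varphi_\nu,\varphi_\nu).$$

**Lemma 1.** *There are a finite positive measure $\rho$ on $\mathcal M_\Lambda$, and a locally bounded Borel function $\Psi$ on $\mathcal M_\Lambda$ with values in the $(2n-2d)$-covectors of $B$, such that*
$$T_\nu(\gamma)\to T(\gamma)=\int\gamma\wedge\Psi\,d\rho .$$
*Here top covectors are identified with numbers by the volume form. Moreover $\mu\circ\theta=0$ on the support of $\rho$.*

*Proof.* Let $a,b$ be compactly supported continuous sections of $\operatorname{Sym}\mathfrak g$. The operators $\operatorname{Op}_\nu(a)$ are uniformly bounded, and
$$\operatorname{Op}_\nu(ab)-\operatorname{Op}_\nu(a)\operatorname{Op}_\nu(b)\to0,\qquad \operatorname{Op}_\nu(\bar a)-\operatorname{Op}_\nu(a)^*\to0$$
in norm. Here $\bar a$ is the conjugate of $a$ as a function on $\mathcal M$.

Modulo null sequences these operators therefore generate a commutative $C^*$-algebra, whose characters are points of $\mathcal M$. An invariant polynomial $a$ acts on a summand of highest weight $\lambda$ by the scalar $a(\lambda/t_\nu)+O(1/t_\nu)$. So the characters lie in $\mathcal M_\Lambda$, and
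$$\limsup\|\operatorname{Op}_\nu(a)\|\le\sup_{\mathcal M_\Lambda}|a|. \tag{5}$$

Let $\varphi_{\nu,I}$ be the components of $\varphi_\nu$ in the basis of forms built from the $dz_j$ and $d\bar z_j$. By (5), the functionals
$$a\mapsto\int h(\operatorname{Op}_\nu(a)\varphi_{\nu,I},\varphi_{\nu,J})$$
converge to a positive semidefinite matrix of measures $\rho_{IJ}$ on $\mathcal M_\Lambda$. Let $\rho$ be its trace. Since $\varphi_\nu$ has pure type, $Q$ and $h$ differ on each component by a sign. So the coefficients of $T$ are linear combinations of the $\rho_{IJ}$. This gives $\Psi$.

For the last assertion we use the estimate underlying [BMZ]. Let $\Theta_j$ be the components of $\theta_\nu+\theta_\nu^*$ in a real orthonormal coframe $\epsilon^j$. They are self-adjoint. Put $c_j=\epsilon^j\wedge-\,\iota_j$ and $\hat c_j=\epsilon^j\wedge+\,\iota_j$. Then $D+D^*=\sum c_j\nabla_j+\sum\hat c_j\Theta_j$, and
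$$(D+D^*)^2=\Big(\sum c_j\nabla_j\Big)^2+\sum\Theta_j^2+\sum c_j\hat c_k(\nabla_j\Theta)_k+\sum_{j<k}\hat c_j\hat c_k[\Theta_j,\Theta_k].$$
The first term is nonnegative. The last two are given by locally bounded elements of $\mathfrak g$, so they are $O(t_\nu)$.

Apply this identity to $\chi_1\varphi_\nu$, where $\chi_1$ is any smooth cut-off function. It gives $\sum\|\chi_1\Theta_j\varphi_\nu\|^2=O(t_\nu)$. Dividing by $t_\nu^2$ and passing to the limit, we find $\int\chi_1^2\sum|\mu(\Theta_j)|^2\,d\rho=0$. $\square$

**Lemma 2.** *Let $\gamma$ be a $(2d-1)$-form in the differentials of $B$ whose coefficients are $C^1$ functions on $\mathcal M$, supported over a fixed compact subset of $B$. Then*
$$|T(D'\gamma)|+|T(D''\gamma)|\le C\sup_{\mathcal M_\Lambda}|\gamma| .$$

*Proof.* By Weierstrass approximation in $C^1$ we may assume that the coefficients are smooth sections of $\operatorname{Sym}\mathfrak g$. The form $Q(\operatorname{Op}_\nu(\gamma)\wedge\varphi_\nu,\varphi_\nu)$ has compact support, so its images under $d$ and $d^c$ have integral zero.

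By the Leibniz rule, $T_\nu(D\gamma)$ and $T_\nu(D^c\gamma)$ are therefore bounded by a constant times
$$\|\operatorname{Op}_\nu(\gamma)\|\,\|\varphi_\nu\|\,\big(\|D\varphi_\nu\|+\|D^c\varphi_\nu\|\big).$$
Now use (5) and the convergence $\Phi_\nu\to\Phi$. $\square$

### Tangency

**Lemma 3.** *Let $a$ be a real $C^1$ function on an open subset of $\mathcal M$. Then $D'a\wedge\Psi=D''a\wedge\Psi=0$ at $\rho$-almost every zero of $a$.*

*Proof.* This is the usual support argument for normal currents. Choose $\beta\in C_c^\infty(\mathbb R)$ with $\beta'(0)=1$. Apply Lemma 2 to $\gamma=\varepsilon\beta(a/\varepsilon)\gamma_0$, where $\gamma_0$ has compact support in the given open set.

As $\varepsilon\to0$, the form $\gamma$ tends uniformly to zero, while $D'\gamma$ tends boundedly to $1_{\{a=0\}}D'a\wedge\gamma_0$. Hence
$$\int_{\{a=0\}}D'a\wedge\gamma_0\wedge\Psi\,d\rho=0$$
for every $\gamma_0$. The same argument applies to $D''$. $\square$

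*Proof of Proposition (3.1).* Let $\rho'$ be the restriction of $\rho$ to the set where $\Psi\wedge\eta^d\ne0$. It is nonzero by (4).

Choose a connected real analytic submanifold $S\subset\mathcal M$ of least dimension with $\rho'(S)>0$. We may take it to be defined, in an open set, by analytic functions $a_1,\dots,a_l$ with independent differentials. A proper analytic subset of $S$ is a countable union of submanifolds of smaller dimension, so it is $\rho'$-null. By Lemma 1, it follows that $\mu\circ\theta=0$ on all of $S$.

The space $\mathcal W$ is the common kernel of the covectors $D'a_j$ and $D''a_j$. By Lemma 3, at $\rho'$-almost every point of $S$ the covector $\Psi$ is divisible by the product of a basis of their span. Since $\Psi\wedge\eta^d\neq0$, the restriction of $\eta^d$ to $\mathcal W$ is nonzero. But $\mathcal W\subset\mathcal W_0\oplus\overline{\mathcal W_0}$, so $\eta$ has rank at least $d$ on $\mathcal W_0$.

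Choose such a point in $\mathcal M_\Lambda$, near which $\mathcal W$ and $\mathcal W_0$ have constant rank, and near which the map on $S$ given by the basic invariant polynomials has constant rank. This excludes only a $\rho'$-null set. Replace $S$ by a small part of the fibre of that map through the chosen point. By (2.4) b), this does not change $\mathcal W$. The new manifold lies in $\mathcal M_\Lambda$. $\square$

## 4. The global case

In this section $\mathcal L$ may be a direct sum of polarised integral VHS, and $G$ need not be connected.

### Harmonic forms and charts

**(4.1)** Fix a Kähler form $\eta$ on $X$, and sections $\sigma_j$ of norm less than $1$ defining the $Y_j$. For small $\varepsilon>0$,
$$\omega=\eta-\varepsilon\sum dd^c\log(-\log\|\sigma_j\|^2)$$
is a complete Kähler metric of Poincaré type on $X^*$.

Let $E$ be a polarised complex VHS with unipotent local monodromy. By [CKS2, KK], applied to $E\oplus\bar E$, the space $IH^*(X,E)$ is the space of $L^2$ harmonic forms for $\omega$. These forms are killed by $D$, $D^c$ and $D^*$, and they have Hodge and Lefschetz decompositions [Zu].

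So if $IH^i(X,E)\ne0$, there is a nonzero primitive harmonic form $\varphi$ of pure type and of degree $n-d$, with $d\ge|n-i|$. The pointwise Hodge–Riemann relations give
$$\Big|\int Q(\varphi,\varphi)\wedge\omega^d\Big|=c_{n,d}\|\varphi\|^2,\qquad c_{n,d}>0 .$$
The form $\eta$ is bounded for $\omega$, and $\omega-\eta$ has a bounded primitive. As in Gromov's argument [Gr], the $L^1$ Stokes theorem on a complete manifold yields
$$\Big|\int_{X^*}Q(\varphi,\varphi)\wedge\eta^d\Big|=c_{n,d}\|\varphi\|^2. \tag{6}$$

We localise (6) in the usual quasi-coordinates. Cover $X$ by finitely many small polydiscs in which $Y=\{q_1\cdots q_l=0\}$. Write $q_j=e^{2\pi iz_j}$ and $z_j=y_j\zeta_j$, where each $y_j$ is a power of $2$ and $\zeta_j$ runs through the box
$$|\operatorname{Re}\zeta_j|<2,\qquad \tfrac14<\operatorname{Im}\zeta_j<4 .$$
This gives local biholomorphisms $\kappa_a:B\to X^*$, with finitely many possible domains $B$. The metrics $\kappa_a^*\omega$ are bounded in $C^\infty$ and uniformly positive.

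Put $b_a=1/\prod y_j$. There are functions $\chi_a$, bounded in $C^1$ and supported in a fixed compact subset of $B$, such that for every integrable top form $\alpha$
$$\int_{X^*}\alpha=\sum_ab_a\int_B\chi_a\,\kappa_a^*\alpha,\qquad \sum_ab_a\int_B\kappa_a^*|\alpha|\le C\int_{X^*}|\alpha| .$$
Indeed, take the product of a partition of unity on $X$, dyadic partitions in the $\operatorname{Im}z_j$, and functions $\beta(\operatorname{Re}\zeta_j)$ with $\sum_{k\in\mathbb Z}\beta(\cdot+k)=1$.

By (6), there is a constant $c'>0$, independent of $E$ and $\varphi$, such that for some $a$
$$\Big|\int_B\chi_a\,\kappa_a^*\big(Q(\varphi,\varphi)\wedge\eta^d\big)\Big|\ge c'\,\|\kappa_a^*\varphi\|^2_{L^2(B)}>0. \tag{7}$$

### Comparison with the strata

**(4.2)** Consider a sequence of charts $\kappa_\nu$. After passing to a subsequence, they come from one polydisc, and each $y_j$ is either constant or tends to infinity. Let $K$ be the set of indices of the second kind. Write the coordinates on $B$ as $(\zeta,w)$, where $\zeta=(\zeta_j)_{j\in K}$. Then $w$ is a local coordinate on $Y_K^*$, and $\kappa_\nu^*\eta$ converges to the pull-back of $\eta|_{Y_K}$.

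Choose $g_\nu\in G(\mathbb R)^\circ$ so that $\Phi_\nu=g_\nu^{-1}\Phi\circ\kappa_\nu$ sends the base point of $B$ to a fixed point. Horizontal maps decrease distances [Sc], so a subsequence converges to a horizontal map $\Phi_\infty$. Let $\mathfrak h_K$ and $\theta_K$ be the monodromy algebra and the Higgs field of $\mathcal L^K$.

**Lemma.** *There is a constant Lie algebra homomorphism $\iota:\mathfrak h_K\to\mathfrak g$, conjugate to the Levi embedding, which is a morphism from the Hodge structure at $w$ to the Hodge structure $\Phi_\infty(\zeta,w)$, for all $(\zeta,w)$. Moreover $\iota(\theta_K(v))=\theta_\infty(0,v)$.*

*Proof.* Let $\psi(w)$ be the limit Hodge filtration along $Y_K^*$. The nilpotent orbit theorem [CKS1, (1.15)] bounds the invariant distance between $\Phi$ and $\exp(\sum_{j\in K}z_jN_j)\psi(w)$ by a constant times $\sum_{j\in K}(\operatorname{Im}z_j)^Ne^{-2\pi\operatorname{Im}z_j}$, for some $N$. Hence
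$$\Phi_\infty(\zeta,w)=\lim g_\nu^{-1}\exp\Big(\sum_{j\in K}y_j\zeta_jN_j\Big)\psi(w). \tag{8}$$

Let $\mathfrak z\subset\mathfrak g$ be the centraliser of the $N_j$, $j\in K$. It is a mixed Hodge substructure of weights $\le0$, and $\mathfrak h_K$ is a Hodge substructure of $\operatorname{Gr}_0\mathfrak z$.

By the norm estimates [CKS1, Ka], an element of $\mathfrak z$ has bounded Hodge norm at the images of the base point. This norm tends to zero if the element lies in $W^K_{-1}$. So, along a subsequence, $\operatorname{Ad}(g_\nu^{-1})|_{\mathfrak z}$ converges to a real homomorphism
$$\iota:\operatorname{Gr}_0\mathfrak z\to\mathfrak g .$$
The exponential in (8) fixes $\mathfrak z$. Therefore $\iota$ maps the filtration $\psi(w)$ into the filtration $\Phi_\infty(\zeta,w)$, and it is a morphism of Hodge structures.

On $\mathfrak h_K$ the map $\iota$ is a limit of conjugates of the Levi embedding. Homomorphisms from a semisimple Lie algebra are rigid, so it is itself such a conjugate.

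Near any point $w_0$ write $\psi(w)=\exp\Gamma(w)\cdot\psi(w_0)$, with $\Gamma(w)$ in the part $\bigoplus_{p<0}I^{p,q}$ of the Deligne splitting of $\mathfrak g$. Transversality gives $e^{-\operatorname{ad}\Gamma}N_j\in F^{-1}\mathfrak g$. On the other hand, $e^{-\operatorname{ad}\Gamma}N_j-N_j$ has components only in degrees $p\le-2$. So this difference vanishes, and $\Gamma(w)\in\mathfrak z$. By (8),
$$\Phi_\infty(\zeta,w)=\exp(\iota\Gamma(w))\,\Phi_\infty(\zeta,w_0).$$
Differentiating at $w_0$ gives the last assertion. $\square$

**(4.3) Proposition.** *Let $E_\nu$ be $\mathfrak g$-variations on $X^*$ with unipotent local monodromy. Suppose that their highest weights are at distance $o(t_\nu)$ from $t_\nu\Lambda$, where $t_\nu\to\infty$ and $\Lambda$ is compact. If $IH^i(X,E_\nu)\ne0$ for infinitely many $\nu$, then*
$$\dim Z-\delta_Z(m)\ge|n-i|$$
*for some $Z\subset X$ and some $m\in\Delta_Z(\Lambda)$.*

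*If $Y$ is empty, it suffices that the least eigenvalue of the Laplacian on $i$-forms stays bounded along a subsequence.*

*Proof.* We may assume $i\ne n$. Choose forms $\varphi_\nu$ as in (4.1), all with the same $d\ge|n-i|$, and charts satisfying (7). Normalise the forms to have norm $1$ on $B$.

Pass to a subsequence as in (4.2), along which the metrics and the cut-off functions also converge. Then the local hypothesis and (4) hold. Proposition (3.1) gives a characteristic manifold $S\subset\mathcal M_\Lambda$ for $\Phi_\infty$. The limit of $\kappa_\nu^*\eta$ involves only $w$, so the projection of $\mathcal W_0$ to the $w$-directions has dimension at least $d$.

Let $\mathcal M^K$ be the space (2.4) of $\mathcal L^K$, and consider
$$\pi:\mathcal M\to\mathcal M^K,\qquad(\zeta,w,\mu)\mapsto(w,\mu\circ\iota).$$
Since $\iota$ is a morphism of variations, $\pi$ sends $D'_u$ and $D''_u$ to the corresponding vectors for the $w$-component of $u$. By the Lemma, $\mu\circ\theta_\infty=0$ implies $\mu\circ\iota\circ\theta_K=0$.

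Shrink $S$ so that $\pi|_S$ has constant rank. Then $\pi(S)$ is a characteristic manifold of rank $\ge d$ for $\mathcal L^K$, and it lies in $\mathcal M^K_{\Lambda'}$ with $\Lambda'=\Delta_{\mathfrak h_K}(\Lambda)$. The Key lemma, applied to $M=Y_K^*$, gives $Z$ and $m$.

Suppose now that $Y$ is empty and the least eigenvalues are bounded. The Laplacian commutes with the Hodge and Lefschetz decompositions. So we may take for $\varphi_\nu$ primitive eigenforms of pure type and norm $1$, of degree $n-d$ with $d\ge|n-i|$. The Kähler identities bound $D\varphi_\nu$, $D^c\varphi_\nu$ and $D^*\varphi_\nu$. Equation (6) holds because $\omega=\eta$, and there are only finitely many charts. Hence (3.1) and (2.5) apply directly. $\square$

## 5. The weight filtration and the main theorems

### Reduction to the strata

**(5.1)** Let $j:X^*\to X$ be the inclusion and $E=V_\lambda\otimes U$. Let $E^K$ be the $W^K$-graded limit of $E$ on $Y_K^*$. It is a polarised complex VHS with unipotent local monodromy, and is in particular semisimple.

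The algebra $\mathfrak h_K$ acts on $E^K$ through the Levi embedding. By the formula $\psi(w)=\exp\Gamma(w)\cdot\psi(w_0)$ in (4.2), the Higgs field of $E^K$ is the action of $\theta_K$. So $E^K$ is an $\mathfrak h_K$-variation. By (2.3), its highest weights lie in $\Delta_{\mathfrak h_K}(\lambda)$.

**Lemma.** *Every simple constituent of the perverse sheaves $Rj_*E[n]$ and $j_!E[n]$ is a direct summand of the intersection complex $IC(Y_K,E^K)$, for some $K$.*

*Proof.* A constituent has the form $IC(Y_K,E')$, with $E'$ a simple local system on $Y_K^*$. Use the description of perverse sheaves along a normal crossing divisor [GGM].

The functor of iterated vanishing cycles along $Y_K^*$ is exact, with values in local systems on the punctured normal bundle. It sends $IC(Y_K,E')$ to the pull-back of $E'$. It sends both extensions of $E$ to the iterated nearby cycles of $E$.

So $E'$ is a constituent of these nearby cycles, and hence of their graded object $E^K$. Since $E^K$ is semisimple, $E'$ is a direct summand. $\square$

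**Remark.** The Lemma is the only form of the decomposition in [EZ] that we need. The more precise formula of [EZ, Theorem 1 v)], in terms of $L/\sum N_jL$, does not hold in general.

To see this, take a nilpotent orbit of rank two on the bidisc with $N_1=N_2\ne0$. At the origin, the stalks of $Rj_*\mathcal L$ and of the intersection complex both have Euler characteristic $0$, and each axis contributes $-1$. So the part supported at the origin has dimension $2$, whereas $L/(N_1L+N_2L)$ has dimension $1$.

**(5.2) Proof of Theorems 1 and 3.** Suppose that $IH^{i-|K|}(Y_K,E_\nu^K)\ne0$ for some $K$ and infinitely many $\nu$. Apply (4.3) to $(Y_K,\mathcal L^K)$, with $t_\nu=|\lambda_\nu|$ and $\Lambda=\Delta_{\mathfrak h_K}(\mu)$. Since $\dim Y_K-(i-|K|)=n-i$, we obtain $Z\subset Y_K$ and $m$ with
$$\dim Z-\delta_Z(m)\ge|n-i| .$$

Here the invariants of $Z$ are computed from $\mathcal L^K$. They agree with those computed from $\mathcal L$. Indeed, for $K'\supset K$ the filtration $W^{K'}$ is the relative weight filtration with respect to $W^K$ [CK]. So the graded limit of $\mathcal L^K$ on $Y_{K'}^*$ is the graded object of the semisimple variation $\mathcal L^{K'}$ for a filtration by subvariations, and is isomorphic to $\mathcal L^{K'}$. The embeddings in $\mathfrak g$ agree up to conjugation by the Levi–Malcev theorem.

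Thus $m\in\Delta_Z(\mu)$, and $|n-i|\le s(\mu)$.

Now let $|n-i|>s(\mu)$ and let $\nu$ be large. By (5.1), every constituent of $Rj_*E_\nu[n]$ and of $j_!E_\nu[n]$ has zero hypercohomology in degree $i-n$. The same is then true of every perverse subquotient. This proves Theorem 1 i). Part ii) is the last assertion of (4.3).

If $s(\mu)=0$, each graded piece of the weight filtration of $Rj_*V_\lambda[n]$ has hypercohomology only in degree $0$. So the spectral sequence degenerates at $E_1$. The dimension formula follows from $\chi(X^*,V_\lambda)=\chi(X^*)\dim V_\lambda$. This proves Theorem 3. $\square$

### Computation of the defect

**(5.3) Proof of Theorem 2.** If $\mathfrak h_Z\ne\mathfrak g$, then $\dim Z\le n-c$. If $\mathfrak h_Z=\mathfrak g$, then $\Delta_Z(\mu)=\{\mu\}$ and $\delta_Z=\delta_X$.

Every component of the zero set of $\mu$ on $\check D_X$ contains a fixed point of a maximal torus. Its codimension is therefore
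$$\#\{\alpha:\ (\alpha,\mu')>0,\ \alpha(H)\ne0\},$$
where $\alpha$ runs through the roots and $\mu'$ is a Weyl conjugate of $\mu$. The noncompact roots are those with $\alpha(H)$ odd. For a simple group and $\mu'\neq0$, the number of noncompact roots with $(\alpha,\mu')>0$ is at least the real rank ([BW, Chapter V], [VZ, §8]). Hence
$$s(\mu)\le n-\min(c,\operatorname{rank}_{\mathbb R}G)\qquad\text{for every }\mu\ne0 .$$

Suppose that $\mu$ is regular and $\mathfrak h_Z=\mathfrak g$. Then $\delta_Z(\mu)=\dim\check D_X$, so $\dim Z-\delta_Z(\mu)$ is at most the dimension of a fibre of the period map. The components of such a fibre are subvarieties with finite monodromy. Hence $s(\mu)\le n-c$.

The cohomology of a finite étale cover is the cohomology of $X$ twisted by a unitary local system. If there were infinitely many exceptional weights, a subsequence would have a limit direction $\mu$. This would contradict Theorem 1. $\square$

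**(5.4) Proof of Theorem 4.** i) The special unitary group of a division algebra of prime degree has no proper nontrivial connected semisimple subgroup over $\mathbb Q$ [GG]. The period map is finite, so $\mathfrak h_Z\ne0$ whenever $\dim Z>0$. Therefore $\mathfrak h_Z=\mathfrak g=\mathfrak{sl}_{p+q}$ for every such $Z$, and $c=n$. The real rank is $\min(p,q)$. The assertions follow from Theorem 2 and Theorem 1.

ii) Here $G=SL_2^g$. The limit directions satisfy $\mu_a>\sum_{b>a}\mu_b$ for all $a$, with $\mu_g>0$.

For any $Z$, the algebra $\mathfrak h_Z$ is a product of copies of $\mathfrak{sl}_2$, embedded diagonally in disjoint sets $J$ of factors. The component of $m\in\Delta_Z(\mu)$ in such a copy is the length of a sum of vectors in $\mathbb R^3$ of lengths $\mu_a$, $a\in J$. It is nonzero by the triangle inequality. So $m$ is regular, and $\delta_Z(m)=\dim\check D_Z$.

The families which degenerate along $Z$ have constant $j$-invariant $\infty$ there. Since the $j$-invariants define a finite map, the period map of $\mathcal L^K$ is generically finite on $Z$. Thus $\dim Z\le\dim\check D_Z$, and $s(\mu)=0$. Theorem 1 applies. $\square$

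**Examples.** Let $X_0$ be the Shimura variety of Theorem 4 i), and let $X=X_0\times\mathbb P^k$. Then $c=\dim X_0$. Since $\chi(X_0)\ne0$, we have $H^c(X,V_\lambda)\ne0$ for all large $\lambda$ in a regular cone. So the range in Theorem 2 ii) cannot be enlarged.

If instead $X$ is the blow-up of $X_0$ at a point, then $H^2(X,V_\lambda)\ne0$ for every $\lambda$, whatever the real rank. So the term $c$ cannot be omitted from Theorem 2 i).

## References

[An] Y. André, Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part, *Compositio Math.* 82 (1992).

[BCFN] D. Blázquez-Sanz, G. Casale, J. Freitag, J. Nagloo, A differential approach to Ax–Schanuel, I, arXiv:2102.03384.

[BMZ] J.-M. Bismut, X. Ma, W. Zhang, Asymptotic torsion and Toeplitz operators, *J. Inst. Math. Jussieu* 16 (2017).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

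[CK] E. Cattani, A. Kaplan, Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure, *Invent. Math.* 67 (1982).

[CKS1] E. Cattani, A. Kaplan, W. Schmid, Degeneration of Hodge structures, *Ann. of Math.* 123 (1986).

[CKS2] E. Cattani, A. Kaplan, W. Schmid, $L^2$ and intersection cohomologies for a polarizable variation of Hodge structure, *Invent. Math.* 87 (1987).

[CL] M. Cekić, T. Lefeuvre, Semiclassical analysis on principal bundles, arXiv:2405.14846.

[De1] P. Deligne, Théorie de Hodge II, *Publ. Math. IHÉS* 40 (1971).

[De2] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.

[DF] K. Diederich, J. E. Fornaess, Pseudoconvex domains with real-analytic boundary, *Ann. of Math.* 107 (1978).

[DW] Y. Deng, B. Wang, $L^2$-vanishing theorem and a conjecture of Kollár, arXiv:2409.11399.

[EZ] F. El Zein, Deligne–Hodge–DeRham theory with coefficients, arXiv preprint, February 2007.

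[GG] S. Garibaldi, P. Gille, Algebraic groups with few subgroups, *J. London Math. Soc.* 80 (2009).

[GGM] A. Galligo, M. Granger, P. Maisonobe, $\mathcal D$-modules et faisceaux pervers dont le support singulier est un croisement normal, *Ann. Inst. Fourier* 35 (1985).

[GL] M. Green, R. Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville, *Invent. Math.* 90 (1987).

[Gr] M. Gromov, Kähler hyperbolicity and $L_2$-Hodge theory, *J. Differential Geom.* 33 (1991).

[GS] V. Guillemin, S. Sternberg, Geometric quantization and multiplicities of group representations, *Invent. Math.* 67 (1982).

[GSS] L. Guerrero Sánchez, H. Souza, Asymptotics of rational representations for algebraic groups, arXiv:2405.17360.

[Ka] M. Kashiwara, The asymptotic behavior of a variation of polarized Hodge structure, *Publ. RIMS* 21 (1985).

[KK] M. Kashiwara, T. Kawai, The Poincaré lemma for variations of polarized Hodge structure, *Publ. RIMS* 23 (1987).

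[Ko] J. J. Kohn, Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions, *Acta Math.* 142 (1979).

[LS] J.-S. Li, J. Schwermer, On the Eisenstein cohomology of arithmetic groups, *Duke Math. J.* 123 (2004).

[MPPR] J. Miller, P. Patzt, D. Petersen, O. Randal-Williams, Uniform twisted homological stability, arXiv:2402.00354.

[Ra] M. S. Raghunathan, On the first cohomology of discrete subgroups of semisimple Lie groups, *Amer. J. Math.* 87 (1965).

[Sa] M. Saito, Mixed Hodge modules, *Publ. RIMS* 26 (1990).

[Sc] W. Schmid, Variation of Hodge structure: the singularities of the period mapping, *Invent. Math.* 22 (1973).

[VZ] D. Vogan, G. Zuckerman, Unitary representations with non-zero cohomology, *Compositio Math.* 53 (1984).

[Zu] S. Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric, *Ann. of Math.* 109 (1979).
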